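\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\KZ}{\mathrm{KZ}}
\newcommand{\ptau}{{}^p\tau}
\newcommand{\sHom}{\mathcal{H}om}
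\DeclareMathOperator{\MS}{SS}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\newcommand{\defterm}[1]{\textbf{#1}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\title{Quantum Betti Langlands duality for $\GL_N$ at every level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify the factorization homology of quantum $\GL_N$ over a closed surface of any genus with a derived category of twisted nilpotent sheaves on $\Bun_N$, for every $q\in\C^\times$, roots of unity included. When $q^2$ has order at least $N$, this is the quantum Betti Langlands equivalence conjectured by Ben-Zvi and Nadler. For the finitely many other values of $q$, the equivalence holds after microlocalizing to generically regular Higgs fields. The proof combines Laumon's Fourier transforms with the representation theory of rational Cherednik algebras.
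\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Classical Betti duality}
Let $X$ be a connected smooth projective complex curve of genus $g$ with canonical bundle $\omega$, and let $\Bun_N$ be the stack of rank $N$ vector bundles on $X$. A cotangent vector to $\Bun_N$ is a Higgs field $\theta:E\to E\otimes\omega$. We write $\cN\subset T^*\Bun_N$ for the Lagrangian of nilpotent Higgs fields. We write $\reg\subset T^*\Bun_N$ for the open set of Higgs fields which are regular, that is cyclic, at the generic point of $X$.

The Betti Langlands correspondence, formulated by Ben-Zvi and Nadler \cite{BZN} and now a theorem \cite{GR}, describes sheaves with singular support in $\cN$ by ind-coherent sheaves on the character stack of $X$. Quasi-coherent sheaves see only the tempered part of this category. The nilpotent sheaves they miss are those whose singular support avoids $\reg$ \cite{FR}.

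\subsection{Quantum Betti duality}
Both sides deform. Fix $q\in\C^\times$, and let $\ell\in\{1,2,\dots,\infty\}$ be the order of $q^2$. On the spectral side one has the factorization homology
\[
\cZ_q(X)=\int_X\Rep_q(\GL_N)
\]
of the derived category of representations of Lusztig's quantum group (Section \ref{sec:skein}). For a torus and generic $q$, this is a derived form of the category of strongly equivariant $\mathcal D_q(\GL_N)$-modules, whose character theory was developed by Gunningham, Jordan and Vazirani \cite{GJV}.

On the automorphic side, fix $o\in X$ and let $\cL$ be the line bundle with fibers
\[
\cL(E)=\det R\Gamma\bigl(X,E((g-1)o)\bigr).
\]
A \defterm{$q$-twisted sheaf} on $\Bun_N$ is a complex of sheaves of $\C$-vector spaces on the punctured total space of $\cL$ which is locally constant along the fibers, with monodromy $q^{-2}$. Let $\Sh_{q,\cN}(\Bun_N)$ be the category of $q$-twisted sheaves with singular support in $\cN$. Ben-Zvi and Nadler conjectured that it is equivalent to $\cZ_q(X)$; see \cite{BZN} and \cite[\S1.1]{Bo2}. Our main result is the following.

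\begin{theorem}\label{main}
Suppose that $\ell\ge N$. For $X$ of any genus there is an equivalence of dg categories
\[
\LL:\Sh_{q,\cN}(\Bun_N)\xrightarrow{\ \sim\ }\cZ_q(X).
\]
It takes the perverse t-structure to the t-structure in which points colored by tilting modules are projective.
\end{theorem}

This covers every $q$ which is not a root of unity, and all but finitely many roots of unity. It is the combination of two statements. Let $\Sh_{q,\cN}(\Bun_N;\reg)$ be the category of $q$-twisted sheaves $F$ with $\MS(F)\cap\reg\subset\cN$, modulo those with $\MS(F)\cap\reg=\emptyset$.

\begin{theorem}\label{main:all}
For every $q\in\C^\times$ there is an equivalence
\[
\LL:\Sh_{q,\cN}(\Bun_N;\reg)\xrightarrow{\ \sim\ }\cZ_q(X).
\]
The functor $\Hom(P,\LL(-))$, for $P$ a collection of points colored by exterior powers and a power of the determinant, is the microstalk along a component of $\cN\cap\reg$, and every component occurs. The empty skein corresponds to the everywhere regular Higgs bundles of degree zero.
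\end{theorem}

\begin{theorem}\label{main:generic}
Suppose that $\ell\ge N$, and let $F$ be any $q$-twisted sheaf on $\Bun_N$. If $\MS(F)\cap\reg\subset\cN$, then $\MS(F)\subset\cN$. If $\MS(F)\cap\reg=\emptyset$, then $F=0$.
\end{theorem}

\begin{remark}
Some hypothesis on $\ell$ is needed in Theorem \ref{main:generic}: for $q=1$ and $N>1$ the constant sheaf is a counterexample. The bound $\ell\ge N$ is the one under which the exceptional representations of Kazhdan and Patterson \cite{KP} are generic. For $\ell<N$ we do not describe the sheaves killed by the localization. We also do not address compatibility with metaplectic Hecke functors.
\end{remark}

\subsection{Earlier work}
Bogdanova \cite{Bo2} constructed a quantum Betti Langlands functor from Whittaker coefficients, leaving open whether it is an equivalence, and proved non-vanishing results for those coefficients \cite{Bo1}. Our functor is constructed differently, and we do not compare the two. Park \cite{Pa} constructed the metaplectic spectral action. The de Rham quantum correspondence at irrational level is the subject of the preprint \cite{OA}. We use none of these results, nor the classical correspondence.

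The tower of Fourier transforms in Section \ref{sec:tower}, and its description on cotangent bundles, go back to Drinfeld and Laumon \cite{La,FGV}. The link between its first step and Cherednik algebras is due to Gan, Finkelberg and Ginzburg \cite{GG,FG}; see also Nevins \cite{Ne}. The principle that Whittaker coefficients are microstalks comes from \cite{FR,NT}. In the classical setting one must show that the sheaves produced by the tower descend to $\Bun_N$, which \cite{FGV} reduces to a vanishing theorem. Our main new step is to microlocalize first. Descent then follows from a codimension estimate (Lemma \ref{lem:descent}) which is independent of $q$.

\subsection{Skein theory and $\mathcal D_q$-modules}
Let $\mathrm{SkCat}(X)$ be the skein category of $X$ colored by tilting modules. By Cooke's theorem \cite{Co}, its modules form the heart of $\cZ_q(X)$. Theorems \ref{main} and \ref{main:all} therefore give the following.

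\begin{corollary}
Suppose that $\ell\ge N$. The category of $q$-twisted nilpotent perverse sheaves on $\Bun_N$ is equivalent to $\mathrm{SkCat}(X)\text{-}\mathrm{mod}$. The skein algebra of $X$ is the endomorphism algebra of the projective perverse sheaf which corepresents the everywhere regular microstalk. In particular, $\Sh_{q,\cN}(\Bun_N)$ depends only on the oriented surface underlying $X$.
\end{corollary}

If $g=1$ and $q$ is not a root of unity, the dictionary of \cite{BZBJ,GJV} turns this into an equivalence between strongly equivariant $\mathcal D_q(\GL_N)$-modules and twisted nilpotent perverse sheaves on the moduli of bundles on an elliptic curve. The universal Hotta--Kashiwara module corresponds to the projective just described.

\subsection{Structure of the paper}
Section \ref{sec:skein} writes $\cZ_q(X)$ as a limit of small skein categories of discs. Section \ref{sec:micro} proves three lemmas on microlocal categories. Section \ref{sec:tower} uses Fourier transforms to pass from bundles with a section to pairs consisting of a matrix and a covector. In Section \ref{sec:local} we compute the resulting local categories by means of Cherednik algebras. Section \ref{sec:global} assembles them and proves Theorem \ref{main:all}. Section \ref{sec:generic}, which relies only on Section \ref{sec:micro}, proves Theorem \ref{main:generic}.

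\section{Quantum groups, skein categories and factorization homology}\label{sec:skein}

\begin{notation}
For a small $\C$-linear category $\mathcal C$, we write $\Mod(\mathcal C)$ for the derived $\infty$-category of contravariant linear functors from $\mathcal C$ to vector spaces, with its standard t-structure. Limits of such categories are taken along restriction functors.
\end{notation}

\subsection{Tilting modules}
Let $\cT$ be the ribbon category of tilting modules for Lusztig's form of $U_q(\mathfrak{gl}_N)$. Let $\cT^+=\bigoplus_d\cT^+_d$ be the subcategory of polynomial ones, graded by degree. We put $\Rep_q(\GL_N)=\Mod(\cT)$. This is the ind-completion of the bounded derived category of finite-dimensional representations.

Let $V$ be the vector representation and $\det=\wedge^NV$. The braiding $T$ of $V\otimes V$ satisfies $(T-q)(T+q^{-1})=0$ and acts by $q$ on the highest weight vector. The twist of $V$ is $q^N$, and the double braiding of $V$ with $\det$ is $q^2$.

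Let $H_d$ be the Hecke algebra. For a partition $\nu$ of $d$ put
\[
y_\nu=\sum_{w\in\mathfrak S_\nu}(-q)^{-\mathrm{length}(w)}T_w,\qquad \wedge^\nu=y_\nu V^{\otimes d}=\textstyle\bigotimes_a\wedge^{\nu_a}V.
\]
Let $\cS_d$ be the category whose objects are the right $H_d$-modules $y_\nu H_d$. We recall the following from \cite[Ch.~4]{Do} and \cite{Br}.

\begin{proposition}\label{prop:schur}
The assignment $y_\nu H_d\mapsto\wedge^\nu$ is a full functor $\cS_d\to\cT^+_d$, whose image generates under sums and summands. Restriction identifies $\Mod(\cT_d^+)$ with the full subcategory of objects of $\Mod(\cS_d)$ which vanish at every $\nu$ with $\nu_1>N$.
\end{proposition}

For the last assertion, note that the functor is fully faithful for $\GL_M$ with $M\ge d$. Truncation from $\GL_M$ to $\GL_N$ is a quotient of highest weight categories, hence a Verdier quotient of derived categories. Its kernel is generated by the $\wedge^\nu$ with $\nu_1>N$.

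\subsection{Factorization homology}
A \defterm{multidisc} is an open set $U\subset X$ which contains $o$ and is a finite disjoint union of discs. Its skein category $\Sk(U)$, completed under sums and summands, is equivalent to $\cT^{\otimes\pi_0(U)}$. The multidiscs containing a given finite set form a cofiltered poset. By \cite[A.3.1, 5.5.2.13]{Lu} they therefore compute factorization homology:
\[
\cZ_q(X)=\lim_U\Mod(\Sk(U)).
\]
The total degree of the colors gives a decomposition $\cZ_q(X)=\prod_{\delta\in\mathbb Z}\cZ_q(X)_\delta$.

\begin{notation}\label{not:n}
From now on we fix $\delta$. For a large integer $n$ put
\[
r=n-(N-1)(g-1),\qquad d=\delta+Nr.
\]
Let $\Sk_n(U)\subset\Sk(U)$ be generated under sums and summands by the objects with $\det^{-r}$ at $o$ and exterior powers of total degree $d$ at other points. We denote these objects by $\wedge^\nu$, where $\nu$ now consists of one partition for each disc. Since $\det^{-r}=\det^{-r-1}\otimes\wedge^NV$, we have $\Sk_n(U)\subset\Sk_{n+1}(U)$.
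\end{notation}

\begin{proposition}\label{prop:limit}
We have $\cZ_q(X)_\delta\simeq\lim_n\lim_U\Mod(\Sk_n(U))$.
\end{proposition}

\begin{proof}
Put $\cA=\Mod(\cT)$ and $\cA^+=\Mod(\cT^+)$, and write $\cA(-)$, $\cA^+(-)$ for their factorization homologies. The right side is the degree $\delta$ part of the factorization homology with coefficients $\cA$ at $o$ and $\cA^+$ elsewhere. By excision \cite{AFT,BZBJ}, this homology is $\cA^+(X')\otimes_{\cA^+(S)}\cA$, where $X'$ is the complement of a disc and $S$ is an annulus.

As an $\cA^+$-module, $\cA$ is the colimit of $\cA^+$ along multiplication by $\det$. Hence $\cA\otimes_{\cA^+}\cA\simeq\cA$. If $\Sigma$ is a disc with $h$ handles and a marked boundary interval, excision now gives
\[
\cA^+(\Sigma)\otimes_{\cA^+}\cA\simeq(\cA\otimes_{\cA^+}\cA)^{\otimes h}\otimes_{\cA^{\otimes2h}}\cA\simeq\cA(\Sigma).
\]
Applying this to $S$ and to $X'$, we find $\cA^+(X')\otimes_{\cA^+(S)}\cA(S)\simeq\cA(X')$. Tensoring over $\cA(S)$ with $\cA$ gives the claim.
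\end{proof}

\subsection{Braids}
Fix a nowhere vanishing smooth vector field $v$ on $X\setminus o$. It has index $2-2g$ at $o$. Let $\Pi_n(U)$ be the fundamental groupoid of the space $\Conf_d(U\setminus o)$ of unordered configurations. Coloring the points by $V$ and framing them by $v$ gives a functor $\Pi_n(U)\to\Sk_n(U)$. By Proposition \ref{prop:schur}, braids span all morphisms between the objects in its image. A counterclockwise loop of one point around $o$ acts by
\begin{equation}\label{eq:flux}
q^{-2r+N(2-2g)}=q^{2(1-g-n)}.
\end{equation}

\begin{lemma}\label{lem:rigid}
Let $n\le n'$ and $U\subset U'$, and let $F':\Sk_n(U)\to\Sk_{n'}(U')$ be the tautological functor. Let $F$ be another linear functor, with $F(\wedge^\nu)\cong F'(\wedge^\nu)$ for all $\nu$. Then any isomorphism between the restrictions of $F$ and $F'$ to $\Pi_n(U)$ extends uniquely to an isomorphism $F\cong F'$.
\end{lemma}

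\begin{proof}
View the objects of both categories as modules over tensor powers of the quantum group. Factor $y_\nu=\mathsf s_\nu\mathsf p_\nu$ as a surjection onto $\wedge^\nu$ followed by an injection. The map $F(y_\nu)=F'(y_\nu)$ has image $F'(\wedge^\nu)$. It factors through $F(\wedge^\nu)$, which has the same dimension. So $F(\mathsf p_\nu)$ is surjective, $F(\mathsf s_\nu)$ is injective, and $F(\wedge^\nu)$ is identified with $F'(\wedge^\nu)$ in the only possible way. This is natural in $f:\wedge^\nu\to\wedge^\kappa$, because $\mathsf s_\kappa f\mathsf p_\nu$ is a linear combination of braids.
\end{proof}

\section{Microlocal categories of sheaves}\label{sec:micro}

\begin{notation}
For a manifold or smooth complex stack $Y$, we write $\Sh(Y)$ for the $\infty$-category of all complexes of sheaves, twisted by a line bundle when one is given. On a stack, singular support is tested on smooth charts. Our reference is \cite{KS}; for its extension to unbounded complexes see \cite{RS,Zh}. Weakly constructible sheaves may have stalks of infinite dimension.
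\end{notation}

For $Z\subset T^*Y$ closed and conic, the subcategory $\Sh_Z(Y)$ of sheaves with singular support in $Z$ is stable under limits and colimits. Let $\Omega$ be the complement of $Z$, and put $\Sh(Y;\Omega)=\Sh(Y)/\Sh_Z(Y)$. This quotient is equivalent to the right orthogonal of $\Sh_Z(Y)$, whose objects we call \defterm{$\Omega$-local}. A morphism is an \defterm{isomorphism on $\Omega$} if its cone lies in $\Sh_Z(Y)$.

For a closed conic complex Lagrangian $\Lambda\subset\Omega$, let $\Sh_\Lambda(Y;\Omega)$ be the subcategory defined by $\MS(F)\cap\Omega\subset\Lambda$. Each smooth point $p\in\Lambda$ gives a \defterm{microstalk} functor $m_p$ on it, namely vanishing cycles for a test function \cite[\S\S7.5, 8.6, 10.3]{KS}. We normalize $m_p$ to be exact for the perverse t-structure. It commutes with limits and colimits, and up to isomorphism it depends only on the component containing $p$. Microstalks at generic points are jointly conservative.

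\begin{lemma}\label{lem:param}
For sheaves on $P\times Y$, with $P$ a manifold, the condition $\MS(F)\subset T^*P\times Z$ is preserved by $A\otimes-$ and $\sHom(A,-)$ for $A\in\Sh(P)$. It is also preserved by inverse and direct images, of both kinds, along maps of the factor $P$.
\end{lemma}

\begin{proof}
In the estimates \cite[6.4.4, 6.4.5]{KS}, the $T^*Y$-components of the sequences which occur converge, so their limits lie in $Z$. For direct images use \cite[5.4.4]{KS} and exhaust $P$ by relatively compact open sets.
\end{proof}

\begin{lemma}\label{lem:linear}
Let $f:Y\to P$ be a map of manifolds with $Z+f^*T^*P\subset Z$. Let $P'\subset P$ be open, and let $\jmath:Y'=f^{-1}(P')\to Y$ be the inclusion. Then $\jmath_!$ takes $\Sh_Z(Y')$ into $\Sh_Z(Y)$. Consequently:
\begin{enumerate}
\item $\jmath^*$ preserves $\Omega$-local sheaves, and being $\Omega$-local can be checked on an open cover of $P$;
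\item an $\Omega$-local sheaf whose singular support over $Y'$ lies in $Z$ vanishes on $Y'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Push $F\in\Sh_Z(Y')$ forward along the graph $Y'\to P'\times Y$, which is a closed embedding. By hypothesis the result has singular support in $T^*P'\times Z$. Its direct image on $Y$ is $\jmath_!F$, so Lemma \ref{lem:param} applies. Part (1) follows by adjunction and the sheaf property of $\sHom$. In (2), the restriction to $Y'$ is orthogonal to itself.
\end{proof}

The same proof applies to equivariant sheaves and to conic sheaves, provided $P'$ is invariant.

\begin{lemma}\label{lem:prop}
Let $I$ be an open interval with cotangent coordinate $\tau$, and let $p:I\times Y\to Y$ be the projection. Suppose that $\MS(F)\subset\{\tau=0\}\cup(T^*I\times Z)$. Then for each half-open interval $J\Subset I$, the sheaves $p_!(\C_J\otimes F)$ and $p_*\sHom(\C_J,F)$ lie in $\Sh_Z(Y)$.
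\end{lemma}

\begin{proof}
We may assume $J=[-1,1)$. Let $S=(-\infty,1+\epsilon)$, with cotangent coordinate $\sigma$, and let $W=\{(u,s):-s\le u<s\}\subset I\times S$. The sheaf $\C_W$ is the fiber of a map between constant sheaves on two closed half-spaces bounded by Lipschitz graphs over $S$. Hence $\tau=0$ implies $\sigma=0$ on $\MS(\C_W)$.

Let $G\in\Sh(S\times Y)$ be the direct image of $\C_W\otimes F$, or of $\sHom(\C_W,F)$. By \cite[6.4.5, 5.4.4]{KS}, the set $\MS(G)\cap(T^*S\times\Omega)$ lies in $\{\sigma=0\}$. By involutivity \cite[6.5.2, 6.5.4]{KS}, it is then invariant under translation in $s$. Since $G$ vanishes for $s<0$, this set is empty. Now restrict to $s=1$, using the $!$-restriction in the second case, and apply Lemma \ref{lem:param}.
\end{proof}

\section{Bundles with a section and their Fourier transforms}\label{sec:tower}

\begin{notation}
Let $\cB\subset\Bun_N$ be the component of degree $\delta$. With $n,d$ as in Notation \ref{not:n}, put $L_k=\omega^{k-1}(-no)$. Let $Q_k$ be the stack of injections $s_k:L_k\to E_k$, where $E_k$ is a coherent sheaf of rank $k$ and degree $d+\sum_{a\le k}\deg L_a$. We write $p:E_k\to E_{k-1}$ for the cokernel of $s_k$.

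Thus $E_0$ is torsion of length $d$, and $\deg E_N=\delta$. Let $Y_n\subset Q_N$ be the open substack where $E=E_N$ is locally free, with projection $\pi_n:Y_n\to\cB$. Sheaves on $Q_k$ are twisted by $\cL(E_k)$, which equals $\cL(E_{k-1})$ up to a constant line.
\end{notation}

\subsection{The tower}
The tangent complex of $Q_k$ is $R\Hom(E_{k-1},E_k)[1]$. So $Q_k$ is smooth, and a covector is a map $\phi_k:E_k\to E_{k-1}\otimes\omega$. A covector on $Q_{k+1}$ determines a section $s_k=\phi_{k+1}s_{k+1}$ of $E_k$. When $s_k$ is injective, it also determines a covector $\phi_k$ on $Q_k$, the map induced by $\phi_{k+1}$ on cokernels. Conversely,
\begin{equation}\label{eq:inverse}
E_{k+1}\cong\{(a,b)\in E_k\oplus(E_k\otimes\omega):\phi_k(a)=p(b)\},
\end{equation}
since both sides are extensions of $E_k$ by $L_{k+1}$. We obtain open embeddings $T^*Q_1\subset T^*Q_2\subset\dots\subset T^*Q_N$.

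\begin{proposition}\label{prop:tower}
For open conic $\Omega\subset T^*Q_1$ there are equivalences $\Sh(Q_k;\Omega)\simeq\Sh(Q_{k+1};\Omega)$, compatible with shrinking $\Omega$. They preserve singular supports and microstalks in $\Omega$. If an $\Omega$-local sheaf on $Q_k$ is algebraically weakly constructible, then so is the corresponding $\Omega$-local sheaf on $Q_{k+1}$.
\end{proposition}

\begin{proof}
Work over a quasi-compact open substack of the stack of sheaves $E_k$ containing the image of $T^*Q_1$. There we can write $R\Hom(L_k,E_k)=[A\to B]$ with $A,B$ vector bundles. Then $Q_k$ is open in the kernel $A_0\subset A$, and $Q_{k+1}=[A^*/B^*]$ by Serre duality.

Twisted sheaves on $A$ and $A^*$ are automatically conic, because dilations come from scalar automorphisms of $E_k$. The Fourier--Sato transform is an equivalence between them. It preserves singular supports and, after a shift, microstalks, under $T^*A^*\cong T^*A$ \cite[5.5.5, 10.3.18]{KS}, \cite{Bry}. It therefore identifies $\Sh(Q_{k+1})$, the sheaves on $A^*$ constant along $B^*$, with sheaves supported on $A_0$. Restriction from $A_0$ to $Q_k$ becomes an equivalence after localizing to $\Omega$. On $\Omega$-local sheaves its inverse is $*$-extension, which gives the constructibility statement.

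It remains to see that the induced map of cotangent bundles is the one above. We absorb a sign into the automorphism $-1$ of the fibers. The point of $A_0$ attached to $\phi_{k+1}$ is its restriction to the fiber $\Ext^1(E_k,L_{k+1})$, which is $\phi_{k+1}s_{k+1}$. On the fiber product of $Q_k$ and $Q_{k+1}$, two corresponding covectors differ by the differential of the pairing between $s_k$ and the extension class. Deformations coming from $\Ext^1(E_{k-1},E_{k+1})$ leave this pairing unchanged. By Serre duality, the two resulting maps $E_{k+1}\to E_{k-1}\otimes\omega$ agree, so $\phi_k$ is induced by $\phi_{k+1}$.
\end{proof}

\subsection{Cyclic covectors}
A covector $\phi$ at $(E,s)\in Y_n$ lifts locally on $X$ to a Higgs field $\tilde\phi$. The section
\[
\Wr(\phi)=s\wedge\tilde\phi s\wedge\dots\wedge\tilde\phi^{N-1}s
\]
of a twist of $\det E$ is independent of the lift.

\begin{definition}
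Let $\Omega_n=\{\Wr\neq0\}=T^*Y_n\cap T^*Q_1$. Let $\Lambda_n\subset\Omega_n$ be the set of covectors $\pi_n^*\theta$ in $\Omega_n$ with $\theta$ nilpotent. For $\phi\in\Omega_n$, write $\dv\phi\in X^{(d)}$ for the divisor of $\Wr(\phi)$, which is the support cycle of $E_0$. For open $U\subset X$, let $Q_1(U)\subset Q_1$ and $\Omega_n(U)\subset\Omega_n$ be the preimages of $U^{(d)}$.
\end{definition}

Let $D\subset X$ be a disc. By uniformization it has a coordinate $z$ identifying it with the unit disc or with $\C$. Then $Q_1(D)=\fX_D/\GL_d$, where $\fX=\mathfrak{gl}_d\times(\C^d)^*$ and $\fX_D$ consists of the pairs $(x,j)$ with the spectrum of $x$ in $D$. Explicitly, $E_0=\C^d$ with $z$ acting by $x$, and $E_1$ is generated by $\C^d$ and $s_1$ subject to $(z-x)u+j(u)s_1=0$. The line bundle $\cL$ is given by the determinant character.

A covector is determined by $\phi_1(u)=yu$ and $\phi_1(s_1)=i$, subject to the moment map equation
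\[
\mu(x,y,i,j)=[x,y]+ij=0.
\]
For a multidisc, $Q_1(U)$ is a disjoint union of products of such stacks. Let $Z\subset T^*\fX$ be the closed set where some nonzero $x$-stable subspace is killed by $j,jy,\dots,jy^{N-1}$.

\begin{lemma}\label{lem:coords}
In these coordinates $\Omega_n=\mu^{-1}(0)\setminus Z$. On $\Omega_n$ we have $i=0$ and $[x,y]=0$, and $\Lambda_n$ is given by $y^N=0$.
\end{lemma}

\begin{proof}
Iterating \eqref{eq:inverse} gives
\[
E_N=\{(l_0,\dots,l_{N-1})\in E_1^N:\phi_1(l_b)=p(l_{b+1})\text{ for }b<N-1\}.
\]
The torsion of $E_1$ is the largest $x$-stable subspace $K\subset\ker j$. So the torsion of $E_N$ is $\{u:y^bu\in K\text{ for }b<N\}$, which is $x$-stable and killed by all $jy^b$ with $b<N$. Conversely, on any subspace with these two properties, $\mu=0$ gives $xy^b=y^bx$ for $b<N$. Such a subspace therefore lies in the torsion. This proves the first claim.

Outside $Z$, the covector $j$ is cyclic for $x$ and $y$, so $i=0$ by \cite[\S2.2]{Na}. If $\phi$ lifts to a nilpotent $\theta$, then $E_0=E/\langle s,\dots,\theta^{N-1}s\rangle$ and $y$ is induced by $\theta$. Hence $y^N=0$. If $y^N=0$, then $(l_0,\dots,l_{N-1})\mapsto(l_1,\dots,l_{N-1},0)$ is a nilpotent lift.
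\end{proof}

Thus $\Omega_n$ is locally an open subset of the Hilbert scheme $\Hilb$ of $d$ points in the plane, which is the locus in $\mu^{-1}(0)/\GL_d$ where $j$ is cyclic. The locus in $\Hilb$ where $y$ is nilpotent is Lagrangian. Its components $C_\nu$ are indexed by the generic Jordan type $\nu$ of $y$ \cite[Ch.~7, 9]{Na}. The components of $\Lambda_n$ are those with $\nu_1\le N$. We write $m_\nu$ for the microstalk along $C_\nu$. In particular, $m_{(1^d)}$ is the stalk at a point of $\Conf_d\subset X^{(d)}\subset Q_1$.

\section{Local skein categories via Cherednik algebras}\label{sec:local}

\begin{notation}
Put $\cW_n(U)=\Sh_{\Lambda_n}(Y_n;\Omega_n(U))$ and $\cW_n=\cW_n(X)$. By Proposition \ref{prop:tower}, we may regard the objects of $\cW_n(U)$ as $\Omega_n$-local sheaves on $Q_1(U)$. For a multidisc, let $\cW^\infty(U)$ be the category defined in the same way, with $\Omega_n$ replaced by $\Hilb$ and $\Lambda_n$ by $\bigcup_\nu C_\nu$. This amounts to replacing $N$ in Lemma \ref{lem:coords} by an integer at least $d$, so the arguments below apply to it too.
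\end{notation}

\subsection{Descent and nilpotence}

\begin{proposition}\label{prop:weiss}
Restriction of sheaves gives $\cW_n\simeq\lim_U\cW_n(U)$, the limit being over multidiscs.
\end{proposition}

\begin{proof}
Adding a covector pulled back from $X^{(d)}$ replaces $y$ by $y+f(x)$ for a polynomial $f$. This preserves $\mu^{-1}(0)$. It also preserves $\Omega_n$, which is defined by $i=0$, $[x,y]=0$ and the condition that the $jy^bx^a$ with $b<N$ span $(\C^d)^*$. By Lemma \ref{lem:linear}(1), our categories form a subsheaf of the sheaf of categories on $X^{(d)}$ given by all sheaves on $Q_1$. The open sets $U^{(d)}$ containing a given divisor form a cofiltered poset, so they satisfy descent.
\end{proof}

Let $\cM(D)$ be the category of sheaves on $\fX/\GL_d$ which are conic in $x$, and whose Fourier--Sato transform in $x$ is supported where $y$ is nilpotent. Restriction embeds it fully faithfully in $\Sh(Q_1(D))$, since every ray in $\fX$ meets $\fX_D$ in a nonempty interval. We define $\cM(U)$ for multidiscs in the same way. The group $\GL_d$ has finitely many orbits on pairs $(y,j)$ with $y$ nilpotent \cite{GG}. So all objects of $\cM(U)$ have singular support in one algebraic Lagrangian.

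\begin{proposition}\label{prop:nilp}
The category $\cW^\infty(U)$ is the quotient of $\cM(U)$ by the objects whose singular support misses $\Hilb$. The category $\cW_n(U)$ is the full subcategory of $\cW^\infty(U)$ on which $m_\nu$ vanishes whenever $\nu$ has a part larger than $N$.
\end{proposition}

\begin{proof}
We treat one disc; for several, apply each step to each factor. Let $F\in\cW_n(D)$, so that $F$ is right orthogonal to $\Sh_Z$ and $\MS(F)\subset Z\cup\Lambda_n$.

\emph{Step 1: $F$ is conic.} Let $a(u,x,j)=(e^ux,j)$, defined on $I\times\fX_{D'}$ for a smaller disc $D'$ and a short interval $I$. The set $Z$ is invariant under this flow. The symbol $\re\tr(xy)$ of its generator vanishes on $\Lambda_n$. Hence Lemma \ref{lem:prop} shows that $G=p_*\sHom(\C_J,a^*F)$ lies in $\Sh_Z$, for every half-open $J\Subset I$.

On the other hand, for $G'\in\Sh_Z(\fX_{D'}/\GL_d)$ we have
\[
\Hom(G',G)=\Hom(a_!(\C_J\boxtimes G')[1],F)=0,
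\]
because $a_!(\C_J\boxtimes G')\in\Sh_Z$ by Lemmas \ref{lem:linear} and \ref{lem:param}. So $G=0$ for all $J$, which says that $a^*F$ is constant along $I$. Thus $F$ extends to a conic sheaf on $\fX$. Its transform $\hat F$, a sheaf in the variables $(y,j)$, is right orthogonal to the conic sheaves in $\Sh_Z$.

\emph{Step 2: $\hat F$ is supported on $jy^N=0$.} Adding a covector pulled back along $(y,j)\mapsto jy^N$ changes $x$ by a matrix $\sum_{a+b=N-1}y^bwjy^a$, with $w\in\C^d$. This matrix vanishes on the common kernel of $j,\dots,jy^{N-1}$. So $Z$ is preserved, and Lemma \ref{lem:linear}(2) applies.

\emph{Step 3: $\hat F$ is supported on nilpotent $y$.} Let $Z'\subset Z$ be the locus where $j$ is not cyclic for $x$ and $y$. By Step 2, $jy^N=0$ on $\MS(\hat F)\setminus Z'$. There $x$ and $y$ commute and $j$ is cyclic, so $y^N=0$. The set $Z'$ is preserved by $x\mapsto x+f(y)$. Apply Lemma \ref{lem:linear}(2) to $Z'$ and the characteristic polynomial of $y$.

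We have shown that $\cW_n(D)\subset\cW^\infty(D)\subset\cM(D)$, and that $m_\nu$ vanishes on $\cW_n(D)$ for $\nu_1>N$. The $\Hilb$-localization of an object of $\cM(D)$ lies in $\cW^\infty(D)$ by definition. This proves the first assertion. Finally, let $F\in\cW^\infty(D)$ have $m_\nu(F)=0$ for $\nu_1>N$. The map from $F$ to its $\Omega_n$-localization is a map in $\cW^\infty(D)$ which is an isomorphism on every microstalk. So $F\in\cW_n(D)$.
\end{proof}

\begin{corollary}\label{cor:constr}
The $\Omega_n$-local sheaf on $Y_n$ representing an object of $\cW_n$ is algebraically weakly constructible.
\end{corollary}

\begin{proof}
Near any divisor we may take $z$ to be a rational function on $X$. Then the local model for $Q_1$ is algebraic and \'etale. By Proposition \ref{prop:nilp} and the compactness of $X^{(d)}$, the local sheaf on $Q_1$ has singular support in an algebraic Lagrangian. Now apply Proposition \ref{prop:tower}.
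\end{proof}

\subsection{Hamiltonian reduction}
By the Riemann--Hilbert correspondence and its compatibility with Fourier transform \cite{Bry}, $\cM(D)$ is a derived category of twisted equivariant $\mathcal D(\fX)$-modules. It consists of the complexes on whose cohomology the invariant constant coefficient operators in $x$ of positive degree act locally nilpotently.

The twisting parameter $c$ is determined modulo $\mathbb Z$. We normalize it to be the Cherednik parameter of \cite{GGS}, so that increasing $c$ is tensoring with the ample line bundle on $\Hilb$. We take $\re c\gg0$. Let $\mathsf H_c$ be the rational Cherednik algebra of $\mathfrak S_d$. We use the following results.
\begin{enumerate}
\item[(a)] The map $\mu$ is flat. Radial parts identify the Hamiltonian reduction of $\mathcal D(\fX)$ with the spherical subalgebra of $\mathsf H_c$, which is Morita equivalent to $\mathsf H_c$ \cite{GG}, \cite[\S2]{GGS}.
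\item[(b)] Category $\cO_c$ is a highest weight category. Its standard module $\Delta(\kappa)$ has the same composition factors as the costandard module. The functor $\KZ$ is corepresented by a projective whose endomorphism algebra is the Hecke algebra, and it is fully faithful on projectives. It sends $\Delta(d)$ and $\Delta(1^d)$ to the characters given by the two roots of the quadratic relation \cite{GGOR}.
\item[(c)] $\Ext$ groups in $\cO_c$ agree with those in the category of all $\mathsf H_c$-modules \cite[Prop.~4.4]{Et}.
\item[(d)] The $\mathcal D$-module corresponding to $\Delta(\kappa)$ has characteristic cycle $\sum_\nu K_{\kappa\nu}[C_\nu]$ on $\Hilb$, where the $K_{\kappa\nu}$ are Kostka numbers. This is \cite[Thm.~6.7]{GS} together with \cite[\S7]{GGS}; half-integral $c$ is allowed by \cite[\S2.4]{GGS}.
\end{enumerate}

\begin{proposition}\label{prop:O}
There is an equivalence $\cW^\infty(D)\simeq D(\operatorname{Ind}\cO_c)$. Under it each $m_\nu$ is exact, and restriction to $\Conf_d(D)$ is the functor $\KZ$, up to a rank one twist.
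\end{proposition}

\begin{proof}
The functor of $\GL_d$-invariants is exact. It is corepresented by the quotient of $\mathcal D(\fX)$ by the quantum moment map. By (a), the derived endomorphisms of this object form the spherical subalgebra, in degree zero. So the invariants functor has a fully faithful left adjoint. Both functors preserve local nilpotence, because the operators in question act ad-locally nilpotently. By (c), they exhibit $D(\operatorname{Ind}\cO_c)$ as a quotient of $\cM(D)$.

Let $M$ be one of the finitely many simple modules in $\cM(D)$. The semi-invariants of its associated graded form a finitely generated graded module over the homogeneous coordinate ring of $\Hilb$. For $\re c\gg0$, the invariants of $M$ therefore vanish exactly when $\MS(M)$ misses $\Hilb$. So this quotient is the one in Proposition \ref{prop:nilp}.

Where $x$ is regular semisimple, the reduction is a product of reductions with $d=1$. There it is restriction to the locus where $j$ is cyclic for $x$. Since the isomorphism in (a) is given by radial parts, the last claim follows.
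\end{proof}

\subsection{Identification with skeins}
On $\Conf_d(X\setminus o)$, the line $\cL^2$ is the product over the points of the squares of the fibers of $TX((g-1-n)o)$. The vector field $v$ therefore trivializes it. This trivialization has winding number $1$ around the discriminant, and $2(1-g-n)$ around the divisor of configurations containing $o$.

We regard twisted sheaves as sheaves with monodromy $q^{-1}$ on the punctured total space of $\cL^2$. They then restrict to ordinary sheaves on $\Conf_d(X\setminus o)$. The objects corepresenting stalks define a functor $\Pi_n(U)\to\cW_n(U)$, in which a path acts by the inverse of parallel transport.

\begin{proposition}\label{prop:local}
There is an equivalence $\Phi_{n,U}:\Mod(\Sk_n(U))\to\cW_n(U)$, compatible with the functors from $\Pi_n(U)$, under which $\wedge^\nu$ corepresents $m_\nu$.
\end{proposition}

\begin{proof}
All the constructions are compatible with products, so we may take $U=D$ to be a disc. By the winding number above, a loop around $o$ acts by the scalar \eqref{eq:flux} on both sides. After removing this common character we may forget $o$ and take $v=\partial_z$. The trivialization of $\cL^2$ is then the one given by the slice where $x$ is diagonal and $j=(1,\dots,1)$.

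Let $P_\nu\in\cW^\infty(D)$ corepresent $m_\nu$. By Proposition \ref{prop:O}, these are projectives which generate $\cO_c$, and $\KZ=\Hom(P_{(1^d)},-)$. By (b) and (d), $P_\nu$ has a standard filtration with multiplicities $K_{\kappa\nu}$. In particular,
\begin{equation}\label{eq:dim}
P_{(d)}=\Delta(d),\qquad\dim\KZ(P_\nu)=\sum_\kappa K_{\kappa\nu}K_{\kappa,(1^d)}=\dim y_\nu H_d.
\end{equation}

We next find the quadratic relation. For $d=2$, invariant functions are products of a radial function and a spherical harmonic on $\mathfrak{sl}_2$. The radial part of the Laplacian has the form $\partial_t^2+2t^{-1}\partial_t-b(b+1)t^{-2}$, whose exponents have sum $-1$. So the two eigenvalues of a half twist have product $-1$. By (d), $\Delta(1^d)$ restricts to a twisted local system on all of $D^{(d)}$. By the winding number around the discriminant, a half twist acts on $\KZ(\Delta(1^d))$ by $q$. Hence $\End(P_{(1^d)})=H_d$, and half twists act on $\KZ(P_{(d)})$ by $-q^{-1}$.

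As $\KZ$ is fully faithful on projectives, $y_{(d)}\in H_d$ factors as $P_{(1^d)}\to P_{(d)}\to P_{(1^d)}$. Apply this in disjoint subdiscs of $D$ containing $\nu_1,\nu_2,\dots$ points. Restriction to the subdiscs preserves microstalks, so its left adjoint shows that $y_\nu$ factors through $P_\nu$. By \eqref{eq:dim}, it follows that $\KZ(P_\nu)\cong y_\nu H_d$. Full faithfulness now gives $\cW^\infty(D)\simeq\Mod(\cS_d)$, with $m_\nu$ given by evaluation at $\nu$. The result follows from Propositions \ref{prop:nilp} and \ref{prop:schur}.
\end{proof}

\begin{remark}
The equivalence of $\cO_c$ with modules over a $q$-Schur algebra is Rouquier's theorem \cite{Ro}. We have derived it from (d) in order to match microstalks and to fix conventions.
\end{remark}

\section{The equivalence via insertion of determinants}\label{sec:global}

\subsection{Changing $n$}
Let $\iota:Y_n\to Y_{n+1}$ be the closed embedding defined by $s(o)=0$. It has codimension $N$, and $\pi_{n+1}\iota=\pi_n$. We shift the perverse t-structure on $Y_n$, and microstalks, by the relative dimension of $\pi_n$. Then $\pi_n^*$ is exact wherever $\pi_n$ is smooth.

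Recall from \cite[6.4.4]{KS} that $\MS(\iota^*K)\subset\iota^\sharp\MS(K)$. Here $\phi\in\iota^\sharp\MS(K)$ means that, in a chart, there is a sequence $\phi_\alpha\in\MS(K)$ with two properties. Its base points and its components along $Y_n$ converge to those of $\phi$. Moreover $|\phi_\alpha|$ times the distance of the base point from $Y_n$ tends to zero.

\begin{lemma}\label{lem:limit}
Let $\phi_\alpha$ be such a sequence, with $\phi\in\Omega_n$. Then $\phi_\alpha\in\Omega_{n+1}$ for large $\alpha$, and $\dv\phi_\alpha\to\dv\phi+No$. If the $\phi_\alpha$ lie in $\Lambda_{n+1}$, then $\phi=\pi_n^*\theta$ for a unique nilpotent $\theta$, and $\phi_\alpha$ converges to $\iota(\phi):=\pi_{n+1}^*\theta$.
\end{lemma}

\begin{proof}
Let $a\ne o$ be a point with $s(a)\ne0$, and let $z$ be a coordinate centered at $a$. Reglue $E$ at $a$ by $1+\epsilon A/z$, where $A$ is a local endomorphism killing $s$. This defines vector fields on a chart of $Y_{n+1}$ which are tangent to $Y_n$. Their symbols are the matrix entries of the value of a covector at $a$. Symbols of vector fields tangent to $Y_n$ converge along our sequence, so $\phi_\alpha(a)\to\phi(a)$.

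Thus $\Wr(\phi_\alpha)$ converges at all but finitely many points of $X$. Sections of a bounded family of vector bundles converge if they converge at sufficiently many points. This proves the first assertion.

Where $\Wr(\phi)(a)\ne0$, the characteristic polynomial gives an affine bijection from the lifts of $\phi(a)$ to the monic polynomials of degree $N$. So there is a unique nilpotent lift, and it depends continuously on $s(a)$ and $\phi(a)$. If $\phi_\alpha=\pi_{n+1}^*\theta_\alpha$ with $\theta_\alpha$ nilpotent, the $\theta_\alpha$ therefore converge at almost every point of $X$. Hence they converge in $T^*\cB$, which gives the second assertion.
\end{proof}

It follows that $\iota^*$ induces functors $\Sh(Y_{n+1};\Omega_{n+1})\to\Sh(Y_n;\Omega_n)$ and $\cW_{n+1}(U)\to\cW_n(U)$, compatibly with shrinking $U$. On $\cW_{n+1}(U)$ the sequences in the lemma are bounded. So $\iota^*$ agrees there with a shift of $\iota^!$ \cite[6.4.4]{KS}, and it commutes with limits as well as colimits.

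Over a quasi-compact open part of $\cB$, the map $\pi_n$ is an iterate of $\iota$ followed by a smooth map $\pi_{n'}$. Hence the $\pi_n^*$ induce functors
\[
\Sh(\cB;\reg)\to\lim_n\Sh(Y_n;\Omega_n),\qquad
\LL:\Sh_\cN(\cB;\reg)\to\cW:=\lim_n\cW_n,
\]
and $\LL$ commutes with limits. It is conservative, because every $(E,\theta)\in\reg$ has a generically cyclic section for all large $n$.

\begin{lemma}\label{lem:stalk}
Let $K$ be a sheaf on an open part of $Y_{n+1}$ with $\MS(K)\cap\Omega_{n+1}\subset\Lambda_{n+1}$. Let $\phi$ be a generic point of a component $C_\nu$ of $\Lambda_n$, whose image lies in this open part. Then $\iota(\phi)$ is a smooth point of $\Lambda_{n+1}$ on the component obtained by adding a part $N$ at $o$, and $m_\phi(\iota^*K)\cong m_{\iota(\phi)}(K)$.
\end{lemma}

\begin{proof}
By genericity $o\notin\dv\phi$. Let $z$ be a coordinate at $o$, and let $s'$ be the section defining the point of $Y_{n+1}$. Near $o$ we have $E=\cO[\theta]\cdot z^{-1}s'$. So the local factor of $\iota(\phi)$ at $o$ has $x=0$ and $y$ regular nilpotent of size $N$.

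Nearby points of this factor of $\Lambda_{n+1}$ have $x=f(y)$, for a small $f\in\C[y]/(y^N)$. They correspond to $E=\cO[\theta]\cdot(z-f(\theta))^{-1}s'$. In this family $s'(o)$ is $-f(\theta)$ times a generator of the fiber $E_o$. Thus $\Lambda_{n+1}$ is smooth at $\iota(\phi)$, and its projection to $Y_{n+1}$ is transverse to $Y_n$.

By Lemma \ref{lem:limit}, the germ of $\iota^*K$ at $\phi$ depends only on the germ of $K$ at $\iota(\phi)$. By microlocal cut-off \cite[\S6.1]{KS}, we may therefore assume that $\iota$ is non-characteristic for $K$. The claim is then the invariance of microlocal type under transverse pullback \cite[7.5.13]{KS}.
\end{proof}

\begin{proposition}\label{prop:W}
There is an equivalence $\cW\simeq\cZ_q(X)_\delta$ under which the objects $\wedge^\nu$ corepresent the microstalks $m_\nu$.
\end{proposition}

\begin{proof}
By Propositions \ref{prop:limit} and \ref{prop:weiss}, it suffices to make the equivalences $\Phi_{n,U}$ compatible in $U$ and in $n$. Pass to the left adjoints of restriction and of $\iota^*$. These take corepresentatives of microstalks to corepresentatives of microstalks; for $\iota^*$ this is Lemma \ref{lem:stalk}. So they come from functors between the ordinary categories $\Sk_n(U)$, which satisfy the first hypothesis of Lemma \ref{lem:rigid}.

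For an inclusion $U\subset U'$, the functor is compatible with $\Pi_n(U)$ by construction. Lemma \ref{lem:rigid} identifies it with the tautological functor, and the uniqueness in that lemma gives coherence for compositions.

Now let $F_U:\Sk_n(U)\to\Sk_{n+1}(U)$ be the functor coming from $\iota^*$, and let $F'_U$ be the inclusion. For a configuration $\underline a\in\Conf_d(X\setminus o)$, take for $U$ a union of $d+1$ small discs around $o$ and the points of $\underline a$. The objects $F_U(\underline a)$ and $F'_U(\underline a)$ are isomorphic, with endomorphism ring $\C$. The lines $\Hom(F'_U(\underline a),F_U(\underline a))$ therefore form a rank one local system $\varepsilon$ on $\Conf_d(X\setminus o)$. For every $U$ we get $F_U\cong\varepsilon\otimes F_U'$ on $\Pi_n(U)$, compatibly in $U$.

A loop around $o$ is a scalar in $\Sk_n(U)$, so $\varepsilon$ has trivial monodromy along it. The morphism $F_U(q-T)$ factors through $\wedge^2V$, so it kills the highest weight vector of $V\otimes V$. Hence $\varepsilon$ also has trivial monodromy along half twists. Thus $\varepsilon$ extends to $X^{(d)}$. As $\pi_1(X^{(d)})=H_1(X)$ for $d\ge2$, it comes from a rank one local system $\chi$ on $X$.

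Such a $\chi$ defines an automorphism of the whole diagram $\Sk_n(U)$: an object of degree $k$ in a disc $D$ is tensored with the line $\chi(D)^{\otimes k}$. After composing $\Phi_{n+1}$ with this automorphism, $\varepsilon$ is trivial, and Lemma \ref{lem:rigid} gives $F_U\cong F'_U$ compatibly in $U$. We do this successively for each $n$. No further coherence is needed, since the integers $n$ form a chain.
\end{proof}

In particular $\cW$ has a left complete t-structure, detected by microstalks.

\subsection{Descent to $\Bun_N$}
The next lemma rests on the fact that almost every section of a very positive bundle is cyclic for a given generically regular Higgs field.

\begin{lemma}\label{lem:descent}
Let $\cB^\circ\subset\cB$ be open and quasi-compact, and let $b\ge1$. The following holds for all large $n$. If $K\in{}^pD^{\ge0}(Y_n)$ is weakly constructible and $\MS(K)\cap\Omega_n\subset\Lambda_n$, then over $\cB^\circ$ the map
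\[
\pi_n^*\,\ptau_{<b}\,\pi_{n*}K\to\ptau_{<b}K
\]
is an isomorphism on $\Omega_n$.
\end{lemma}

\begin{proof}
Choose $n$ so that the spaces $H=\Hom(L_N,E)$ form a vector bundle over $\cB^\circ$, of rank $h$, which surjects onto the sum of the fibers of $E$ at any $b+1$ distinct points. For $\theta\in\reg$, let $S_\theta\subset H$ be the set of $s$ with $\Wr(\pi_n^*\theta)=0$. At each point of $X$ where $\theta$ is regular, the non-cyclic vectors form a proper closed subset of the fiber. So $S_\theta$ has codimension at least $b+1$.

Work in a chart of $\cB^\circ$, and write $\pi=\pi_n$. The sheaf $K$ is locally constant along dilations of $s$, so $\pi_*$ behaves on it as a proper direct image. Let $\Lambda'$ be the set of $\theta$ such that $\pi^*\theta\in\MS(K)$ at some $s\neq0$. It is closed, conic and isotropic, and it contains $\MS(\pi_*K)$. The fiber of $\pi^*\pi_*K\to K$ has singular support in $\pi^*\Lambda'$ on $\Omega_n$. It suffices to show that its microstalks there lie in degrees greater than $b$.

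Let $(E,\theta)\in\reg$ be a generic point of a Lagrangian component of $\Lambda'$, and let $f$ be a test function at this point. Let $\Psi$ be the complex of vanishing cycles of $K$ for $f\circ\pi$. It is supported on the fiber $H\setminus0$ over $E$, and $\Psi[h]$ lies in ${}^pD^{\geq 0}$ for the unshifted t-structure. For $s\notin S_\theta$, the microstalk of $\pi^*\pi_*K\to K$ at $(E,s,\pi^*\theta)$ is the composite
\[
\Gamma(H\setminus0,\Psi)\to\Gamma(H\setminus S_\theta,\Psi)\to\Psi_s.
\]
The fiber of the first map is cohomology with supports in a variety of dimension at most $h-b-1$. By the perversity bound, it lies in degrees at least $b+1$.

Near a point of $\Omega_n$, the singular support of $K$ consists of covectors pulled back along $\pi$. So $K$ is microlocally a pullback there \cite[6.6.2]{KS}. Hence $\Psi$ is locally constant on $H\setminus S_\theta$, in nonnegative degrees. This space is $2b$-connected, so the fiber of the second map also lies in degrees at least $b+1$.
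\end{proof}

\subsection{Proof of Theorem \ref{main:all}}
By Proposition \ref{prop:W}, we must show that $\LL:\Sh_\cN(\cB;\reg)\to\cW$ is an equivalence. Let $M\in\cW$, and let $K_n$ be the $\Omega_n$-local sheaves on $Y_n$ representing it. They come with maps $\iota^*K_{n+1}\to K_n$ which are isomorphisms on $\Omega_n$. Put
\[
F_n=\pi_{n*}K_n,\qquad\mathbf R(M)=\lim_nF_n.
\]
This is the formula for the right adjoint of $\Sh(\cB;\reg)\to\lim_n\Sh(Y_n;\Omega_n)$. Since $\LL$ is conservative, it is enough to prove two statements:
\begin{enumerate}
\item $\MS(\mathbf R(M))\cap\reg\subset\cN$;
\item each counit map $\pi_n^*\mathbf R(M)\to K_n$ is an isomorphism on $\Omega_n$.
\end{enumerate}

Both $\LL$ and $\mathbf R$ commute with limits, and $\cW$ is left complete. So we may assume that $M\in\cW^{\ge0}$. By Corollary \ref{cor:constr}, $K_n$ is weakly constructible. Its truncation $\ptau_{<0}K_n$ has no microstalks on $\Omega_n$, and $K_n$ is $\Omega_n$-local. Hence $K_n\in{}^pD^{\ge0}$.

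We work over a quasi-compact open $\cB^\circ$ and fix $b\geq1$. Call a sheaf on $Y_n$ \defterm{$b$-small} if its singular support in $\Omega_n$ lies in $\Lambda_n$ and its microstalks lie in degrees at least $b$. By Lemmas \ref{lem:limit} and \ref{lem:stalk}, $\iota^*$ preserves $b$-small sheaves.

For large $n$, Lemma \ref{lem:descent} shows that $\MS(\ptau_{<b}F_n)\cap\reg\subset\cN$, and that $\pi_n^*\,\ptau_{<b}F_n\to K_n$ has $b$-small cone. Applying $\iota^*$ to the same statement for $n+1$, we see that $\pi_n^*\,\ptau_{<b}F_{n+1}\to K_n$ also has $b$-small cone. The two sources have microstalks in degrees less than $b$, so in both cases these are the truncations of the microstalks of $K_n$. Therefore $\ptau_{<b}F_{n+1}\to\ptau_{<b}F_n$ is an isomorphism on $\reg$.

Put $G_b=\lim_n\ptau_{<b}F_n$. Conditions on singular support are stable under limits, so $G_b\to\ptau_{<b}F_n$ is an isomorphism on $\reg$ for large $n$. Thus $\MS(G_b)\cap\reg\subset\cN$. Moreover $\pi_n^*G_b\to K_n$ has $b$-small cone for large $n$, and hence, on applying $\iota^*$, for every $n$.

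The cone of $G_b\to\mathbf R(M)$ is $\lim_n\ptau_{\ge b}F_n$. On a fixed chart, its ordinary cohomological degrees tend to infinity with $b$. So $\mathbf R(M)=\operatorname{colim}_bG_b$, which proves (1). The cone in (2) is the colimit of the cones of $\pi_n^*G_b\to K_n$. It is $b$-small for every $b$, so it has no microstalks. This proves (2), and taking the product over $\delta$ gives the equivalence.

Finally, by Lemma \ref{lem:stalk}, a microstalk of $\pi_n^*F$ is a microstalk of $\pi_{n'}^*F$ at a point where $\pi_{n'}$ is smooth. It is therefore a microstalk of $F$ along $\cN\cap\reg$. Every component occurs, by the existence of cyclic sections. The empty skein has $\delta=0$ and $\nu=(N,\dots,N)$. The local description in Lemma \ref{lem:stalk} shows that $\theta$ is everywhere regular at the generic point of this component. \qed

\section{Genericity via Whittaker averaging}\label{sec:generic}

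That Whittaker averaging kills sheaves with irregular singular support is an idea of F{\ae}rgeman and Raskin \cite{FR}; see also \cite{Bo1,Ta}. We implement it with an auxiliary real variable, in the manner of Tamarkin. We then show that for $\ell\ge N$ the average can be undone.

\begin{notation}
Choose a point of $X$ with coordinate $z$, and put $G_O=\GL_N(\C[[z]])$. Let $\widetilde\Bun$ be the stack of bundles trivialized on the formal disc. All sheaves on it below are pulled back from a finite level. A covector is a Higgs field $\theta$ with a pole at $z=0$. The loop group acts without changing $\theta$ away from this point.

Let $z^\rho=\operatorname{diag}(z^{N-1},\dots,z,1)$. Let $\mathsf I\subset G_O$ be the subgroup of matrices which are upper unitriangular modulo $z$. Put
\[
\sU=z^{-\rho}\,\mathsf I\,z^\rho,\qquad\sU_0=\sU\cap G_O.
\]
Let $\psi:\sU\to\C$ be the sum of the residues of the superdiagonal entries. It is a character trivial on $\sU_0$, and $\sU_0\backslash\sU$ is an affine space. Since $\sU$ is pro-unipotent and preserves a lattice, its action lifts to $\cL$, compatibly with the action of $\sU_0$.
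\end{notation}

\subsection{Proof of Theorem \ref{main:generic}}
Let $Z$ be either the empty set or the set of nilpotent Higgs fields, with poles allowed. Let $Z_{\mathrm{irr}}$ be the set of nowhere regular ones. These sets are closed and invariant under the loop group. We assume $\MS(F)\subset Z\cup Z_{\mathrm{irr}}$, and must prove $\MS(F)\subset Z$.

Define a twisted sheaf $G$ on $\R\times\widetilde\Bun$ by integrating translates of $F$ over the level sets of $\re\psi$. Its stalks are
\[
G_{(t,E)}=\Gamma_c\bigl(\{u\in\sU_0\backslash\sU:\re\psi(u)=t\},\,F_{uE}\bigr).
\]
By Lemma \ref{lem:param}, $\MS(G)\subset T^*\R\times(Z\cup Z_{\mathrm{irr}})$. Also $G$ is equivariant for $\sU$, acting on $\R$ through $-\re\psi$. So any $(\tau,\theta)\in\MS(G)$ satisfies
\[
\operatorname{Res}\tr(\theta\xi)=\pm\tau\,\psi(\xi)\qquad\text{for all }\xi\in\operatorname{Lie}\sU.
\]
This says that $z^\rho\theta z^{-\rho}$ has at most a simple pole, whose residue has entries $\pm\tau$ on the subdiagonal and zeros below it. If $\tau\ne0$, the residue is regular, and so $\theta\notin Z_{\mathrm{irr}}$. Hence $\MS(G)\subset\{\tau=0\}\cup(T^*\R\times Z)$.

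By Lemma \ref{lem:prop} and passage to a colimit, $G^+=p_!(\C_{[0,\infty)}\otimes G)$ has singular support in $Z$. It descends to $\sU_0\backslash\widetilde\Bun$. Let $\varpi:\sU_0\backslash\widetilde\Bun\to\Bun_N$ be the projection, a fibration with fiber the manifold $\sU_0\backslash G_O$. By Lemma \ref{lem:param} again, $F'=\varpi_!G^+$ has singular support in $Z$.

By base change, $F'$ is a Hecke transform of $F$. Its kernel is the direct image of $\C_{\{\re\psi\ge0\}}$ along
\[
\sU_0\backslash\sU/\sU_0\to G_O\backslash\GL_N(\C((z)))/G_O,
\]
and it is twisted by the relative determinant line. At the double coset of $\operatorname{diag}(z^{\kappa_1},\dots,z^{\kappa_N})$, the diagonal torus acts on this line by the weight $\pm\kappa$. So the kernel vanishes there unless $q^{2\kappa_a}=1$ for all $a$.

The entries of elements of $\sU$, and of their inverses, have poles of order at most $N-1$. Hence $|\kappa_a|\le N-1$ on the support of the kernel. Since $\ell\ge N$, only $\kappa=0$ contributes. There $u\in\sU_0$ and $\psi(u)=0$, so
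\[
F'\cong F\otimes\varpi_!\C.
\]
The complex $\varpi_!\C$ is locally constant and nonzero. So $F$ is locally a direct summand of a shift of $F'$, and $\MS(F)\subset Z$. \qed

\subsection{Proof of Theorem \ref{main}}
By Theorem \ref{main:generic}, the functor $\Sh_{q,\cN}(\Bun_N)\to\Sh_{q,\cN}(\Bun_N;\reg)$ is an equivalence. Compose it with the equivalence of Theorem \ref{main:all}. The t-structure of $\cZ_q(X)$ is detected by the objects $\wedge^\nu$. They corepresent microstalks, which are exact for the perverse t-structure. So the composite is t-exact. \qed

\end{document}
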